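\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}

\DeclareMathOperator{\maxdet}{maxdet}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tp}{\intercal}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Subdeterminant Maximization at the Log-Density Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
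We study how well the largest $k\times k$ subdeterminant of an $m\times n$ matrix, $m\le n$, can be approximated in polynomial time. Anari and Vuong obtained the factor $k^{O(k)}$. Writing $k=n^\alpha$, we give for every fixed $\epsilon>0$ a deterministic algorithm with factor $\rho^k$, where
\[ \rho=O\bigl(k^{(1-\alpha)/2+\epsilon}\bigr)\le O\bigl(n^{1/8+\epsilon}\bigr). \]
Any exponent below $1/8$ would improve the exponent $1/4$ for Densest $k$-Subgraph. Under the Dense versus Random conjecture, $1/8$ is optimal, and so is our exponent for the instances with $k\le n^\beta$, for each $\beta\le 1/2$.

The main tool is a decomposition theorem. In any matrix we can either find a minor larger than $2$, or split the matrix into a part of factorization norm $O(\log k)$ and a part whose rows and columns are short with respect to prescribed weights. This makes the log-density method for dense subgraphs applicable to determinants.
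\end{abstract}

\section{Introduction}

For a matrix $A\in\Q^{m\times n}$ and an integer $k\le m\le n$, subdeterminant maximization asks for $k$ rows and $k$ columns attaining
\[ \maxdet_k(A):=\max_{\abs I=\abs J=k}\abs{\det A_{I,J}}. \]
The objective is homogeneous of degree $k$, so we measure the loss per dimension. An algorithm has \emph{rate} $\rho$ if its output satisfies $\rho^k\abs{\det A_{I,J}}\ge\maxdet_k(A)$.

The case $k=m$ is well understood. Following Khachiyan \cite{Kha95} and Di Summa, Eisenbrand, Faenza and Moldenhauer \cite{DEFM15}, Nikolov \cite{Nik15} achieved a constant rate, and some constant rate above $1$ is NP-hard \cite{DEFM15}. Constant rates have recently been obtained under partition constraints as well \cite{BX26,SV26}.

The general case arises in the determinant lower bound on hereditary discrepancy \cite{LSV86,MNT20} and in cross approximation \cite{GT01}. Nikolov asked how well it can be approximated. Anari and Vuong \cite{AV20} proved that local search has rate $k^{O(1)}$, specifically $O(k^4)$, and later obtained a guarantee of the same form for nonsymmetric determinantal point processes \cite{AV22}. The Cauchy--Binet procedure that starts their search, applied to $A^\tp$, has rate $O(\sqrt{m/k})$. Anstreicher, Fampa, Lee, Li and Ponte \cite{AFLLP26} recently gave convex relaxations, Cauchy--Binet reductions to the positive semidefinite case, and an approximation algorithm.

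Our main result is the following. All constants in it are absolute.

\begin{theorem}\label{thm:main}
Let $2\le k\le m\le n$ and $\alpha=\log k/\log n$. For every integer $b\ge1$ there is a deterministic algorithm, running in time $n^{O(b)}$ times a polynomial in the size of $A$, whose rate is $O(\min\{\rho_1,\rho_2,\rho_3\})$, where
\[
\rho_1=k^{\frac{1-\alpha}{2}(1+\frac1b)}\log k,\qquad
\rho_2=\max\{k^{b-1},m/k\}^{\frac1{2b}}\log k,\qquad
\rho_3=\sqrt{\lceil k/b\rceil}.
\]
\end{theorem}

The bound $\rho_3$, which depends only on $k$ and $b$, is the easy part. The main bound is $\rho_1$. Since $k^{1-\alpha}=(n/k)^\alpha=n^{\alpha(1-\alpha)}$, it is polynomially smaller than both $\sqrt k$ and $\sqrt{n/k}$ for every fixed $0<\alpha<1$ and a large enough constant $b$.

\begin{corollary}\label{cor:main}
For every fixed $\epsilon>0$, the rate $O(k^{(1-\alpha)/2+\epsilon})\le O(n^{1/8+\epsilon})$ is attainable in deterministic polynomial time. So is the rate $O(m^{1/6}\log m)$, however large $n$ is.
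\end{corollary}

The exponent $1/8$ is half of the exponent in the $O(n^{1/4+\epsilon})$-approximation of Bhaskara, Charikar, Chlamt\'a\v{c}, Feige and Vijayaraghavan \cite{BCCFV10} for Densest $k$-Subgraph, the problem of finding $k$ vertices that span the most edges. We show that ours cannot be lowered without lowering theirs. The Dense versus Random conjecture is recalled in Section~\ref{sec:lower}.

\begin{theorem}\label{thm:lower}
\begin{enumerate}
\item[(a)] Let $2\le k\le n$. Given a subroutine with rate $\rho$ for all orders $s\le k$ on matrices in $\{0,\pm1\}^{n\times n}$, one can approximate Densest $k$-Subgraph on $n$ vertices within $O(\rho^2\log^3k)$ in randomized polynomial time.
\item[(b)] Assume the Dense versus Random conjecture, and fix $0<\beta\le1/2$ and $\epsilon>0$. No polynomial time algorithm has rate $O(n^{\beta(1-\beta)/2-\epsilon})$ on all instances with $k\le n^\beta$. In particular, none has rate $O(n^{1/8-\epsilon})$.
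\end{enumerate}
\end{theorem}

Under the conjecture, the optimal exponent of $n$ is therefore $\beta(1-\beta)/2$ on the instances with $k\le n^\beta\le\sqrt n$, and $1/8$ on all instances. We do not prove these lower bounds from $\mathrm P\ne\mathrm{NP}$, and we do not claim that $\rho_1$ is optimal at a fixed $\alpha>1/2$.

\subsection{Techniques}

We first reduce the problem to a gap problem: find a minor larger than $2$ in a matrix that has a minor of order at most $k$ larger than $g^k$. The reduction is a local search over the bases of $[\,\Id\mid A/\lambda\,]$, a formulation used by Schork and Gondzio \cite{SG18} for rank revealing elimination. Our search may exchange up to $k$ indices at once, and it lowers $\lambda$ until the order of the submatrix reaches $k$.

For the gap problem we use the log-density method of \cite{BCCFV10}. That method tracks a set of vertices and repeatedly either replaces it by its neighborhood or intersects it with the neighborhood of a guessed vertex. These two steps, and the threshold they lead to, are due to \cite{BCCFV10}. The obstacle in our setting is that density does not force a large determinant. For example, the matrices
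\[
\begin{bmatrix}1&1\\1&1\end{bmatrix}^{\otimes r}
\qquad\text{and}\qquad
\begin{bmatrix}1&1\\1&-1\end{bmatrix}^{\otimes r}
\]
of order $k=2^r$ have the same squared entries, while their absolute determinants are $0$ and $k^{k/2}$. An input may contain many blocks of the first kind, and a dense subgraph algorithm could return any of them.

We therefore use a new graph at every step. Given the current weights, we subtract from the matrix a part of small factorization norm and take the squared entries of the remainder as edge weights. Our decomposition theorem says that either this graph has small weighted degrees, or we find a minor larger than $2$. A part of small factorization norm cannot account for a very large minor, so the submatrix we are looking for remains dense in each of these graphs. The proof of the decomposition builds on the relation between minors and weighted singular values found by Matou\v{s}ek, Nikolov and Talwar \cite{MNT20}.

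\section{Preliminaries}

Logarithms are natural, and $2\le k\le m\le n$ unless stated otherwise. For $S=(I,J)$ with $\abs I=\abs J$ we write $A_S=A_{I,J}$ and call $\abs I$ the \emph{order} of $S$. The minor of order $0$ equals $1$. For a nonnegative vector $w$, we write $w(I)=\sum_{i\in I}w_i$ and $w^I=\prod_{i\in I}w_i$, and $\abs w$ is the sum of all its entries.

We use $\norm{\cdot}$ for the Euclidean and operator norms, $\norm\cdot_F$ for the Frobenius norm, and $\norm\cdot_*$ for the sum of the singular values. The \emph{factorization norm} $\gamma_2(B)$ is the least value of $\max_i\norm{u_i}\cdot\max_j\norm{v_j}$ over all representations $B_{ij}=\langle u_i,v_j\rangle$. It is a norm, it bounds every entry, and it does not increase on passing to a submatrix.

\begin{fact}\label{fact:pair}
Let $Q,B\in\R^{I\times J}$ with $\norm Q\le1$, and let $w\in[0,1]^I$. Then
\[
\sum_{i,j}w_iQ_{ij}B_{ij}\le\sqrt{w(I)}\cdot\min\Bigl\{\gamma_2(B)\sqrt{\abs J},\ \Bigl(\sum_{i,j}w_iB_{ij}^2\Bigr)^{1/2}\Bigr\}.
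\]
\end{fact}
\begin{proof}
Take an optimal representation of $B$, and let $U$ and $V$ have rows $w_iu_i$ and $v_j$. The sum is $\langle U,QV\rangle\le\norm U_F\norm V_F$, which gives the first bound because $w_i^2\le w_i$. The second is the Cauchy--Schwarz inequality, since the rows of $Q$ have norm at most $1$.
\end{proof}

For a matrix $T$ with nonnegative row weights $x$ and column weights $y$, define
\[ Z_t(x,y):=\sum_{\abs I=\abs J=t}x^Iy^J\det(T_{I,J})^2. \]
By the Cauchy--Binet formula, this is the $t$-th elementary symmetric polynomial in the squared singular values of $\diag(x)^{1/2}\,T\diag(y)^{1/2}$. We will also use the bound
\begin{equation}\label{eq:sym}
\sum_{\abs I=t}x^I\le\frac{\abs x^t}{t!}\le\Bigl(\frac{e\abs x}{t}\Bigr)^t.
\end{equation}

The following algorithm is our only external subroutine.

\begin{theorem}[\cite{Nik15}]\label{thm:nik}
There are a constant $c_0\ge1$ and a deterministic polynomial time algorithm that, given a rational positive semidefinite matrix and an integer $t$, finds a principal minor of order $t$ within a factor $c_0^t$ of the largest one.
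\end{theorem}

\section{Subdeterminant Maximization via Pivoting}\label{sec:pivot}

This section derives Theorem~\ref{thm:main} from two lemmas that are proved later.

\begin{definition}
A minor is \emph{large} if its order is at most $k$ and its absolute value exceeds $2$. For $g\ge1$, a \emph{$g$-finder} is an algorithm that on input $T\in\Q^{m\times n}$ either returns the indices of a large minor or gives up. It may give up only if all minors of $T$ of order at most $k$ have absolute value at most $g^k$.
\end{definition}

The first lemma contains most of the work and is proved in Section~\ref{sec:finder}.

\begin{lemma}\label{lem:finder}
There is a deterministic $g$-finder with $g=O(\min\{\rho_1,\rho_2,\rho_3\})$ that runs in time $n^{O(b)}$ times a polynomial in the size of its input.
\end{lemma}

The second turns weights into a submatrix and is proved in Section~\ref{sec:round}.

\begin{lemma}\label{lem:round}
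Let $c_1=ec_0$. Given $T\in\Q^{m\times n}$, rational weights $x,y\ge0$ and $1\le t\le m$, one can find in deterministic polynomial time a pair $S$ of order $t$ with
\[ Z_t(x,y)\le\Bigl(\frac{c_1^2\abs x\abs y}{t^2}\Bigr)^t\det(T_S)^2. \]
\end{lemma}

We recall how minors are compared by pivoting. For an $m\times n$ matrix $B$, label the columns of $P=[\,\Id\mid B\,]$ by the disjoint union $[m]\sqcup[n]$. The map
\[ S=(I,J)\longmapsto\pi(S):=([m]\setminus I)\sqcup J \]
is a bijection from square submatrices of $B$ to sets of $m$ columns of $P$, and $\abs{\det P_{\pi(S)}}=\abs{\det B_S}$. If this value is nonzero, the \emph{tableau} of $B$ at $S$ is the $m\times n$ matrix $T=P_{\pi(S)}^{-1}P_{\overline{\pi(S)}}$. Its rows are labeled by $\pi(S)$ and its columns by the complement $\overline{\pi(S)}$. For any $S'$, expanding $\det(P_{\pi(S)}^{-1}P_{\pi(S')})$ along the columns common to $\pi(S)$ and $\pi(S')$ gives
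\begin{equation}\label{eq:tableau}
\abs{\det B_{S'}}=\abs{\det B_S}\cdot\abs{\det T_{\pi(S)\setminus\pi(S'),\,\pi(S')\setminus\pi(S)}}.
\end{equation}
Every minor of $T$ arises in this way. To \emph{pivot} on a minor is to replace $S$ by the corresponding $S'$. Pivoting on a large minor more than doubles $\abs{\det B_S}$ and changes the order of $S$ by at most $k$.

Suppose that $\abs J<k$, and let $T'$ consist of the rows of $T$ labeled by $J$. The minors of $T'$ of all orders are, up to sign, the maximal minors of $P'=[\,\Id\mid T'\,]$. Applying Theorem~\ref{thm:nik} to $P'^{\tp}P'$ with $t=\abs J$ therefore either finds a large minor of $T$, or shows that all minors of $T'$ have absolute value at most $2c_0^k$. We call this the \emph{row test}; it is skipped if $J$ is empty.

We may assume that $A$ has integer entries and rank at least $k$. Let $H=(2k\max_{i,j}\abs{A_{ij}})^{2k}$, which bounds all minors of $A$ of order at most $2k$.

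\begin{algo}\label{alg:pivot}
Start with $\lambda=H$ and $S=(\emptyset,\emptyset)$.
\begin{enumerate}
\item While $S$ has order less than $k$, run the row test and the finder of Lemma~\ref{lem:finder} on the tableau of $A/\lambda$ at $S$. If either returns a large minor, pivot on it. Otherwise \emph{stall}: set $S_0\leftarrow S$ and $\lambda_0\leftarrow\lambda$, and halve $\lambda$.
\item Let $S_1=S$. Let $x$ and $y$ be the indicator vectors of the rows and columns that occur in $S_0$ or $S_1$. Output the pair given by Lemma~\ref{lem:round} for the matrix $A/\lambda_0$ and $t=k$.
\end{enumerate}
\end{algo}

The first iteration is a stall, since $A/H$ has no large minor. So $S_0$ and $\lambda_0$ are defined.

\begin{proposition}\label{prop:stall}
At every stall, $B=A/\lambda_0$ satisfies $\maxdet_k(B)\le(8c_0g)^k\abs{\det B_{S_0}}$.
\end{proposition}
\begin{proof}
Let $S_0=(I,J)$ and let $(I^*,J^*)$ be optimal. By \eqref{eq:tableau}, the ratio of the two absolute determinants is the absolute value of a minor of the tableau with row set $(I^*\setminus I)\sqcup(J\setminus J^*)$. Take its Laplace expansion along the rows $J\setminus J^*$. There are at most $4^k$ terms. Each is the product of a minor of $T'$ and a minor of order $\abs{I^*\setminus I}\le k$, so it has absolute value at most $2c_0^kg^k$.
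\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first bound the number of iterations. At a stall of order $s<k$, Proposition~\ref{prop:stall} and $\maxdet_k(A)\ge1$ give $\lambda_0^{-k}\le(8c_0g)^kH\lambda_0^{-s}$. Hence $\lambda_0\ge(8c_0g)^{-k}H^{-1}$, and there are polynomially many stalls. The order of $S$ is always below $2k$, so for fixed $\lambda$ the value $\abs{\det(A/\lambda)_S}$ lies between $\min\{1,\lambda^{-2k}\}$ and $H\max\{1,\lambda^{-2k}\}$. Thus each $\lambda$ sees polynomially many pivots. Every tableau is computed directly from $A/\lambda$ and has polynomial size.

Now let $B=A/\lambda_0$ at termination, and let $s_0<k\le s_1<2k$ be the orders of $S_0$ and $S_1$. The pivots after the last stall were made in the matrix $2B$. So $2^{s_1}\abs{\det B_{S_1}}\ge2^{s_0}\abs{\det B_{S_0}}$, and
\[ \abs{\det B_{S_1}}\ge4^{-k}\abs{\det B_{S_0}}. \]
Let $\sigma_1\ge\sigma_2\ge\cdots$ be the singular values of $B$ restricted to the supports of $x$ and $y$, and put $\Pi_t=\sigma_1\cdots\sigma_t$. Singular values do not increase on passing to a submatrix, so $\Pi_{s_i}\ge\abs{\det B_{S_i}}$ for $i=0,1$. If $\sigma_k\ge1$ then $\Pi_k\ge\Pi_{s_0}$, and otherwise $\Pi_k\ge\Pi_{s_1}$. Since $Z_k(x,y)\ge\Pi_k^2$ and $\abs x,\abs y\le3k$, the output $S$ satisfies
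\[
\abs{\det B_S}\ge\frac{\Pi_k}{(3c_1)^k}\ge\frac{\abs{\det B_{S_0}}}{(12c_1)^k}\ge\frac{\maxdet_k(B)}{(96c_0c_1g)^k}.
\]
Multiplying by $\lambda_0^k$ gives the same inequality for $A$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For the first bound use $\rho_1$ with $b=\lceil1/\epsilon\rceil$, and note that $\alpha(1-\alpha)\le1/4$. For the second use $\rho_3$ if $k\le m^{1/3}$, use $\rho_2$ with $b=2$ if $m^{1/3}<k\le m^{2/3}$, and use $\rho_2$ with $b=1$ if $k>m^{2/3}$.
\end{proof}

\section{Log-Density and Finding a Large Minor}\label{sec:finder}

We now prove Lemma~\ref{lem:finder}. The proof uses the following decomposition, which is established in Section~\ref{sec:decomp}.

\begin{theorem}[Decomposition]\label{thm:decomp}
There is a positive integer $L=O(\log k)$, depending only on $k$, with the following property. Let $T\in\Q^{m\times n}$ have entries in $[-2,2]$, and let $p,q\ge0$ be rational row and column weights with $\abs p,\abs q\le k$. In deterministic polynomial time one can either find a large minor of $T$, or find rational matrices $F,E$ with $T=L(F+E)$ such that, for all $i$ and $j$,
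\[
\gamma_2(F)\le1,\qquad\abs{E_{ij}}\le1,\qquad\sum_{i'}p_{i'}E_{i'j}^2\le1,\qquad\sum_{j'}q_{j'}E_{ij'}^2\le1.
\]
If the input numbers have at most $\nu$ bits each, the output numbers have at most $n^{O(1)}\nu$ bits each.
\end{theorem}

A \emph{weighting} is a vector with entries in $[0,1]$, indexed either by the rows or by the columns. The finder explores a forest of weightings. It stops as soon as any of its steps produces a large minor.

\begin{algo}\label{alg:finder}
On input $T$:
\begin{enumerate}
\item Examine all minors of order at most $\min\{b,k\}$. If none is large, the entries of $T$ lie in $[-2,2]$.
\item Apply Theorem~\ref{thm:decomp} with $p_i=k/m$ and $q_j=k/n$. Write the result as $T=L(F^0+G)$, so that
\begin{equation}\label{eq:degrees}
\sum_jG_{ij}^2\le n/k\quad\text{for all }i,\qquad\sum_iG_{ij}^2\le m/k\quad\text{for all }j.
\end{equation}
\item Take the indicator vectors of single columns as roots, at depth $0$. At each nonzero row weighting $w$ of depth less than $b$, apply Theorem~\ref{thm:decomp} with $p=kw/\abs w$ and $q=0$ to get $T=L(F+E)$. The children of $w$ are its \emph{expansion} $w^+$, a column weighting, and its \emph{restrictions} $w|_j$ for all columns $j$, which are row weightings:
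\[ (w^+)_j=\min\Bigl\{1,\sum_iw_iG_{ij}^2\Bigr\},\qquad(w|_j)_i=w_iE_{ij}^2. \]
Treat column weightings in the same way, with rows and columns interchanged.
\item Give up.
\end{enumerate}
\end{algo}

There are $n^{O(b)}$ nodes, and bit lengths grow by a factor $n^{O(1)}$ per level. This gives the claimed running time. By construction,
\begin{equation}\label{eq:mass}
\bigl|\,w|_j\,\bigr|\le\abs w/k,\qquad\abs{w^+}\le(n/k)\abs w,
\end{equation}
and $n/k$ may be replaced by $m/k$ when $w$ is a column weighting.

For the analysis, suppose that Algorithm~\ref{alg:finder} gives up. Fix a real number $d\ge1$, and assume that
\begin{equation}\label{eq:assume}
T\text{ has a minor of order at most $k$ with absolute value above }\bigl(L(8\sqrt d+1)\bigr)^k.
\end{equation}
We will reach a contradiction for two choices of $d$. We begin by extracting the analogue of a subgraph of large minimum degree.

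\begin{claim}\label{clm:core}
There are nonempty sets $I,J$, each of size at most $k$, and $Q\in\R^{I\times J}$ with $\norm Q\le1$, such that every row sum and every column sum of $(Q_{ij}G_{ij})_{i\in I,j\in J}$ is at least $4\sqrt d$.
\end{claim}
\begin{proof}
Let $S$ index the minor in \eqref{eq:assume}, and let $s\ge1$ be its order. The AM--GM inequality gives $\norm{T_S}_*>L(8\sqrt d+1)s$. Choose an orthogonal $Q$ with $\langle Q,T_S\rangle=\norm{T_S}_*$. Fact~\ref{fact:pair} gives $\langle Q,F^0_S\rangle\le s$, so $\langle Q,G_S\rangle>8\sqrt d\,s$.

Repeatedly delete a row or column of $(Q_{ij}G_{ij})$ whose current sum is below $4\sqrt d$. There are at most $2s$ deletions, so the total stays positive and a nonempty submatrix remains. Deletions do not increase $\norm Q$.
\end{proof}

The next claim bounds from below the weight that each step places on $I$ or $J$. It also holds with rows and columns interchanged.

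\begin{claim}\label{clm:step}
Let $w$ be a row weighting of depth less than $b$ with $w(I)>0$.
\begin{enumerate}
\item[(a)] If $w(I)\ge k/d$, then $(w|_j)(I)>(d/k)\,w(I)$ for some $j\in J$.
\item[(b)] If $\abs w\le k$, then $w^+(J)>d\,w(I)$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $T=L(F+E)$ be the decomposition computed at $w$. Then $G=(F-F^0)+E$ and $\gamma_2(F-F^0)\le2$. By Claim~\ref{clm:core},
\begin{equation}\label{eq:core}
4\sqrt d\,w(I)\le\sum_{i\in I,\,j\in J}w_iQ_{ij}G_{ij}.
\end{equation}

For (a), apply the first bound of Fact~\ref{fact:pair} to $F-F^0$ and the second to $E$. After dividing by $\sqrt{w(I)}$, we get
\[ 4\sqrt{d\,w(I)}\le2\sqrt k+\Bigl(\sum_{j\in J}(w|_j)(I)\Bigr)^{1/2}. \]
Since $k\le d\,w(I)$, the sum is at least $4d\,w(I)$. It has at most $k$ terms.

For (b), let $J_1=\{j\in J:(w^+)_j=1\}$ and $J_2=J\setminus J_1$. Every column satisfies $\sum_iw_iE_{ij}^2\le\abs w/k\le1$. Splitting $G$ as above, the columns in $J_1$ contribute at most $3\sqrt{w(I)\abs{J_1}}$ to \eqref{eq:core}, and $\abs{J_1}=w^+(J_1)$. For $j\in J_2$ we have $(w^+)_j=\sum_iw_iG_{ij}^2$. So the second bound of Fact~\ref{fact:pair}, applied to $G$ itself, shows that these columns contribute at most $\sqrt{w(I)\,w^+(J_2)}$. Hence
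\[ 4\sqrt{d\,w(I)}\le3\sqrt{w^+(J_1)}+\sqrt{w^+(J_2)}\le\sqrt{10\,w^+(J)}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:finder}]
We prove the three bounds in turn.

\emph{The bound $\rho_1$.} Assume \eqref{eq:assume} with $d=k^{(1-\alpha)(1+1/b)}$. For a nonzero weighting $w$, let $\kappa(w)$ be $w(I)$ or $w(J)$, according to its side, and define
\[ \phi(w):=\frac{\kappa(w)}{\abs w^\alpha}. \]
Since $\kappa(w)\le\min\{\abs w,k\}$, we always have $\phi(w)\le k^{1-\alpha}$. The root given by a column in $J$ has $\phi=1$.

Consider a node $w$ of depth less than $b$ with $\phi(w)\ge1$. If $\abs w>k$, then $\kappa(w)>k^\alpha\ge k/d$. By Claim~\ref{clm:step}(a) and \eqref{eq:mass}, some restriction multiplies $\phi$ by more than $(d/k)k^\alpha$. If $\abs w\le k$, then by Claim~\ref{clm:step}(b) and \eqref{eq:mass}, the expansion multiplies $\phi$ by more than $d(n/k)^{-\alpha}$. As $n^\alpha=k$, both factors equal
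\[ d/k^{1-\alpha}=k^{(1-\alpha)/b}\ge1. \]
So some node of depth $b$ has $\phi>k^{1-\alpha}$, a contradiction. Thus \eqref{eq:assume} fails, and we may take $g=L(8\sqrt d+1)=O(\rho_1)$.

\emph{The bound $\rho_2$.} Assume \eqref{eq:assume} with $d^b=\max\{k^{b-1},m/k\}$. We show that for $r=1,\dots,b$ there is a row weighting $w$ of depth $r$ with
\[ \abs w\le m/k^r\qquad\text{and}\qquad w(I)>d^r/k^{r-1}. \]
For $r=1$, expand a root in $J$. If $r<b$, then $d\ge k^{1-1/b}\ge k^{r/(r+1)}$, so $w(I)>k/d$, and Claim~\ref{clm:step}(a) gives the next weighting. At $r=b$, the inequality $w(I)\le\abs w$ yields $d^b<m/k$, a contradiction. So we may take $g=O(\rho_2)$.

\emph{The bound $\rho_3$.} This uses only the first step, and we may assume $b\le k$. Split the rows of a square submatrix of order at most $k$ into groups of size $b$ and at most one smaller group. By Cauchy--Binet, a group of $r$ rows has Gram determinant at most $4\binom kr\le4(ek/b)^r(b/r)^r$, and $(b/r)^r\le e^b$. By Fischer's inequality, the squared determinant is at most the product of these Gram determinants, hence at most $4^ke^k(ek/b)^k$. So we may take $g=2e\sqrt{k/b}$.
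\end{proof}

\section{A Decomposition of Matrices with Small Minors}\label{sec:decomp}

This section proves Theorem~\ref{thm:decomp}. We enlarge the weights $p,q$ until every row and column is well represented by the weighted matrix. A regularized cross approximation then gives $F$. If the enlargement runs for too long, we find a large minor.

For weights $x,y\ge0$ with $\abs x,\abs y\le2k$, put
\[ X=\diag(x),\qquad Y=\diag(y),\qquad M=X^{1/2}TY^{1/2}. \]
Let $\mathcal D$ be the set of powers of two in $[1,k]$, and let $\ell=\abs{\mathcal D}=O(\log k)$. We measure progress by the nonnegative potential
\[ \Psi(x,y):=\sum_{\mu\in\mathcal D}\mu\log\det\bigl(\Id+\mu^{-2}M^\tp M\bigr). \]
It is unchanged if $M^\tp M$ is replaced by $MM^\tp$.

\subsection{Bounding the Potential}

\begin{lemma}\label{lem:potential}
There is an absolute integer constant $c_3$ such that, given rational weights as above with $\Psi(x,y)>c_3k\ell$, one can find a large minor of $T$ in polynomial time.
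\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:round} for $t=1,\dots,k$, and suppose that none of the resulting minors is large. Then $Z_t:=Z_t(x,y)\le(c_2k/t)^{2t}$ for these $t$, where $c_2=4c_1$.

Let $z_1\ge z_2\ge\cdots$ be the eigenvalues of $M^\tp M$, and let $\tau_t=\sum_{i\ge t}z_i$. Clearly $z_t^t\le Z_t$. Also $\tau_t^t\le t!\,Z_t$. Indeed, $t!\,Z_t$ is the sum of $z_{i_1}\cdots z_{i_t}$ over ordered tuples of distinct indices, and after fewer than $t$ indices are chosen the remaining eigenvalues sum to at least $\tau_t$. Thus
\[ z_t\le(c_2k/t)^2\qquad\text{and}\qquad\tau_t\le c_2^2k^2/t\qquad(1\le t\le k). \]
For $\mu\in\mathcal D$, take $t=\lceil k/\mu\rceil\le k$. Bounding the terms with $i<t$ by an integral, we get
\[
\sum_i\log\Bigl(1+\frac{z_i}{\mu^2}\Bigr)
\le\int_0^\infty\log\Bigl(1+\frac{c_2^2k^2}{\mu^2s^2}\Bigr)ds+\frac{\tau_t}{\mu^2}
\le(\pi c_2+c_2^2)\frac k\mu.
\]
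So $\Psi(x,y)\le c_3k\ell$ for $c_3=\lceil\pi c_2+c_2^2\rceil$, contrary to the hypothesis.
\end{proof}

\subsection{Enlarging the Weights}

Let $a_i$ be the $i$-th row of $TY^{1/2}$, written as a column vector, and let $a'_j$ be the $j$-th column of $X^{1/2}T$. Define
\[ h(z):=\sum_{\mu\in\mathcal D}\frac{\mu}{\mu^2+z}. \]
The \emph{score} of row $i$ is $a_i^\tp h(M^\tp M)a_i$, and the score of column $j$ is $a_j'^{\tp}h(MM^\tp)a'_j$. These are weighted sums of ridge leverage scores \cite{AM15} at $\ell$ scales. They are rational and can be computed exactly, by the identity
\begin{equation}\label{eq:rational}
Y^{1/2}(\mu^2\Id+M^\tp M)^{-1}Y^{1/2}=(\mu^2\Id+YT^\tp XT)^{-1}Y
\end{equation}
and its counterpart for columns. Put $\theta=2c_3\ell$.

\begin{lemma}\label{lem:weights}
In polynomial time one can find either a large minor of $T$, or weights $x\ge p$ and $y\ge q$ with $\abs x,\abs y\le2k$ for which all scores are at most $\theta$. The entries of $x-p$ and $y-q$ are multiples of $1/(8k)$.
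\end{lemma}
\begin{proof}
Start with $(x,y)=(p,q)$ and let $\eta=1/(8k)$. While some row or column has score above $\theta$, add $\eta$ to its weight, for at most $8k^2$ steps. The total added weight is at most $k$, so $\abs x,\abs y\le2k$ throughout. In particular $\norm{a_i}^2,\norm{a'_j}^2\le8k$.

A step at row $i$ adds $\eta a_ia_i^\tp$ to $M^\tp M$. By the matrix determinant lemma, $\Psi$ grows by
\[
\sum_{\mu\in\mathcal D}\mu\log\bigl(1+\eta\,a_i^\tp(\mu^2\Id+M^\tp M)^{-1}a_i\bigr)
\ge\frac\eta2\,a_i^\tp h(M^\tp M)a_i>\frac{\eta\theta}2,
\]
where we used $\log(1+u)\ge u/2$ on $[0,1]$. The same holds for a step at a column. If all $8k^2$ steps are taken, then $\Psi>k\theta/2=c_3k\ell$, and Lemma~\ref{lem:potential} finds a large minor.
\end{proof}

\subsection{From Small Scores to the Decomposition}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
We may assume that Lemma~\ref{lem:weights} returns weights $x,y$. Then $\norm M^2\le\norm M_F^2\le16k^2$. For $0\le z\le16k^2$, let $\mu$ be the largest element of $\mathcal D$ with $\mu\le\sqrt{1+z}$. Either $2\mu>\sqrt{1+z}$ or $2\mu>k$, and in both cases $\sqrt{1+z}\le9\mu$. Hence
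\[ h(z)\ge\frac{\mu}{\mu^2+z}\ge\frac1{18\sqrt{1+z}}. \]
It follows that the vectors
\[ u_i:=(\Id+M^\tp M)^{-1/4}a_i,\qquad v_j:=(\Id+MM^\tp)^{-1/4}a'_j \]
have squared norm at most $18\theta$. Define
\[ \hat F:=TY^{1/2}(\Id+M^\tp M)^{-1}M^\tp X^{1/2}T,\qquad\hat E:=T-\hat F. \]
Since $M^\tp(\Id+MM^\tp)^{1/4}=(\Id+M^\tp M)^{1/4}M^\tp$, we have
\[ \hat F_{ij}=a_i^\tp(\Id+M^\tp M)^{-1}M^\tp a'_j=\bigl\langle u_i,\ (\Id+M^\tp M)^{-1/2}M^\tp v_j\bigr\rangle. \]
The matrix $(\Id+M^\tp M)^{-1/2}M^\tp$ has norm at most $1$. So $\gamma_2(\hat F)\le18\theta$ and $\abs{\hat E_{ij}}\le18\theta+2$. Next,
\begin{align*}
X^{1/2}\hat E&=\bigl(\Id-M(\Id+M^\tp M)^{-1}M^\tp\bigr)X^{1/2}T=(\Id+MM^\tp)^{-1}X^{1/2}T,\\
\hat EY^{1/2}&=TY^{1/2}\bigl(\Id-(\Id+M^\tp M)^{-1}M^\tp M\bigr)=TY^{1/2}(\Id+M^\tp M)^{-1}.
\end{align*}
Taking a column of the first identity and a row of the second gives
\[ \sum_ix_i\hat E_{ij}^2\le\norm{v_j}^2\le18\theta,\qquad\sum_jy_j\hat E_{ij}^2\le\norm{u_i}^2\le18\theta. \]
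Set $L=18\theta+2$, $F=\hat F/L$ and $E=\hat E/L$. The required bounds follow because $x\ge p$ and $y\ge q$. Finally, \eqref{eq:rational} gives $\hat F=T(\Id+YT^\tp XT)^{-1}YT^\tp XT$. So the output is rational, and Cramer's rule gives the bound on its bit length.
\end{proof}

\section{A Rounding Algorithm}\label{sec:round}

It remains to prove Lemma~\ref{lem:round}. The procedure is a weighted version of the one that Anari and Vuong \cite{AV20} use to start their search.

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Let $B=T\diag(y)T^\tp$. Apply Theorem~\ref{thm:nik} to $B$ to get a set $I$ of $t$ rows. Then apply it to $T_{I,[n]}^\tp T_{I,[n]}$ to get a set $J$ of $t$ columns. By Cauchy--Binet and \eqref{eq:sym},
\begin{align*}
Z_t(x,y)&=\sum_{\abs{I'}=t}x^{I'}\det B_{I',I'}\le\Bigl(\frac{ec_0\abs x}{t}\Bigr)^t\det B_{I,I},\\
\det B_{I,I}&=\sum_{\abs{J'}=t}y^{J'}\det(T_{I,J'})^2\le\Bigl(\frac{ec_0\abs y}{t}\Bigr)^t\det(T_{I,J})^2.
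\end{align*}
So $S=(I,J)$ has the required property.
\end{proof}

\section{A Reduction from Densest Subgraphs}\label{sec:lower}

We finish with Theorem~\ref{thm:lower}. The Dense versus Random problem was introduced in \cite{BCCFV10}, and its hardness was conjectured in \cite{CDK12}. We need the following case of the formulation in \cite{CDM17}, read as applying to randomized algorithms. Matching sum-of-squares and low-degree lower bounds are proved in \cite{JPRX23,DMW23}.

\begin{conjecture}[Dense versus Random]\label{conj:dvr}
Fix $0<\beta\le1/2$ and a sufficiently small $\eta>0$, and let $k=\lfloor n^\beta\rfloor$. No polynomial time algorithm distinguishes, with high probability, the random graph $G(n,n^{-\beta})$ from every $n$-vertex graph that has a $k$-vertex subgraph of average degree at least $k^{1-\beta-\eta}$.
\end{conjecture}

Fix a graph on $n$ vertices. Let $f(U)$ be the number of edges inside $U$, and let $\delta_k=\max_{1\le\abs U\le k}f(U)/\abs U$. As in the Godsil--Gutman estimator \cite{GG81}, let $W$ be the adjacency matrix with an independent uniform sign on each nonzero entry. The next lemma combines the singular value argument of \cite{MNT20} with degree weights; see \cite{Tom25} for related bounds on factorization norms of graphs.

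\begin{lemma}\label{lem:sign}
With probability at least $1/2$, the quantity $\Lambda:=\max_{1\le s\le k}\maxdet_s(W)^{1/s}$ satisfies $\Lambda^2=\Omega(\delta_k/\log^3k)$.
\end{lemma}
\begin{proof}
Assume $\delta_k>0$ and let $U$ attain it. Let $y_i\ge1$ be the degree of $i$ inside $U$, so that $\abs y=2f(U)$. For $i,j\in U$, put
\[ M_{ij}=W_{ij}\sqrt{y_j},\qquad R_{ij}=W_{ij}/\sqrt{\max\{y_i,y_j\}}. \]
Each edge contributes at least $1$ to $\langle M,R\rangle$, so $f(U)\le\norm M_*\norm R$.

A sum of fixed $r\times r$ matrices $B_a$ with independent uniform signs has expected norm at most $\sqrt{2v\log(2r)}$, where $v=\max\{\norm{\sum_aB_aB_a^\tp},\norm{\sum_aB_a^\tp B_a}\}$ \cite[Theorem 4.1.1]{Tro15}. The rows and columns of $R$ have norm at most $1$, so this applies with $v\le1$. By Markov's inequality, $\norm R\le\sqrt{8\log(2k)}$ with probability at least $1/2$.

For $t\le\abs U$, the $t$-th singular value of $M$ satisfies $\sigma_t^{2t}\le Z_t(\mathbf1,y)$, computed for the matrix $W_{U,U}$. By \eqref{eq:sym}, $\sigma_t\le e\Lambda\sqrt{2\abs Uf(U)}/t$. Summing over $t$ gives
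\[ f(U)\le O(\log^{3/2}k)\,\Lambda\sqrt{\abs Uf(U)}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For a pair $(I,J)$ of order $s\ge1$, the AM--GM inequality gives
\[ \abs{\det W_{I,J}}^{2/s}\le\frac{\norm{W_{I,J}}_F^2}{s}\le\frac{4f(I\cup J)}{\abs{I\cup J}}. \]
Run the subroutine on $W$ for $s=1,\dots,k$, repeat with $n$ independent signings, and keep the densest set $V=I\cup J$. By Lemma~\ref{lem:sign}, with probability at least $1-2^{-n}$,
\begin{equation}\label{eq:dense}
\abs V\le2k\qquad\text{and}\qquad f(V)/\abs V\ge\delta_k/K,\qquad\text{where }K=O(\rho^2\log^3k).
\end{equation}

For (a), we pass to exactly $k$ vertices in the standard way \cite{BCCFV10}. Let $f^*$ be the optimum. Repeatedly find a set as in \eqref{eq:dense} and delete its edges, until the union $U$ of these sets has more than $k$ vertices or no edges remain. If half of the edges of a fixed optimal solution are deleted while $\abs U\le k$, then the last such $U$, padded to $k$ vertices, is a $2$-approximation. Otherwise $\delta_k\ge f^*/(2k)$ at the start of every round. The final $U$ then has between $k$ and $3k$ vertices and spans at least $f^*/(2K)$ original edges. Deleting vertices of minimum degree until $k$ remain keeps at least a fraction $\binom k2/\binom{3k}2\ge1/15$ of them. We output the better of the two candidates.

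For (b), suppose that the rate $\rho=O(n^{\beta(1-\beta)/2-\epsilon})$ is attainable, and take $\eta\le\epsilon$ in Conjecture~\ref{conj:dvr}. In the dense case, \eqref{eq:dense} gives
\[ f(V)/\abs V=\Omega\bigl(n^{2\epsilon-\beta\eta}/\log^3n\bigr), \]
which exceeds $2\log n$ for large $n$. In the random case, fix $u\le2k$ and let $r=\lceil2u\log n\rceil$. For large $n$, the probability that some $u$ vertices span at least $r$ edges is at most
\[ n^u\Bigl(\frac{eu^2n^{-\beta}}{2r}\Bigr)^r\le n^u\Bigl(\frac{e}{2\log n}\Bigr)^r\le n^{-u}. \]
So with high probability every set of at most $2k$ vertices has density below $2\log n$. Comparing $f(V)/\abs V$ with $2\log n$ distinguishes the two cases, contradicting the conjecture.
\end{proof}

\end{document}
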